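\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\BlockDiff}{\widetilde{\mathrm{Diff}}}
\newcommand{\BlockHomeo}{\widetilde{\mathrm{Homeo}}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\oU}{\mathrm{U}}
\newcommand{\oO}{\mathrm{O}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\GO}{\mathrm{G}/\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
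\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem*{nquestion}{Question}
\theoremstyle{remark}
\newtheorem*{nex}{Example}
\newtheorem*{nrem}{Remark}

\begin{document}

\title{Pseudoisotopy classes of diffeomorphisms of Hopf surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the group of pseudoisotopy classes of diffeomorphisms of $S^1\times L$ for every $3$-dimensional lens space $L$ of odd order, and up to finite groups for every spherical space form in place of $L$. It has rank at most two, whereas surgery theory predicts groups of unbounded rank, and the prediction is correct for homeomorphisms. The obstruction comes from one-parameter families of instantons of higher rank.
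\end{abstract}

\maketitle

A \emph{pseudoisotopy} between two diffeomorphisms of a closed manifold $X$ is a diffeomorphism of $X\times[0,1]$ that has them as its two ends. We write $\pi_0\BlockDiff(X)$ for the group of pseudoisotopy classes and $\pi_0\BlockHomeo(X)$ for its topological counterpart.

For an orientable $4$-manifold with trivial or free fundamental group, a smooth pseudoisotopy class is determined by its homotopy class \cite{Kreck,KK}. Krannich and Kupers showed that this fails for other fundamental groups \cite{KK}. They obtain an $s$-cobordism from surgery theory and add copies of $S^2\times S^2$ until it becomes a product. The later examples of Orson, Powell and Randal-Williams \cite{OPRW} involve such a stabilisation too. None is needed in higher dimensions, or for homeomorphisms of $4$-manifolds with good fundamental group, which leads to:

\begin{nquestion}Which of the pseudoisotopy classes that surgery theory predicts for a closed smooth $4$-manifold are realised by diffeomorphisms of the manifold itself?
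\end{nquestion}

We answer this for the Hopf surfaces $X=S^1\times Y$, where $Y=S^3/G$ for a nontrivial finite group $G\subset\SO(4)$ that acts freely. Call a diffeomorphism of $X$ \emph{linear} if it has the form $(x,y)\mapsto(a(x),\theta(x)y)$ with $a\in\oO(2)$ and $\theta\colon S^1\ra\Isom(Y)$. These form a group $\Lin(X)$ with
\[\pi_0\Lin(X)\cong\big(\pi_1\Isom(Y)\rtimes\pi_0\Isom(Y)\big)\rtimes\bfZ/2.\]
The elements of $\pi_1\Isom(Y)$ are the \emph{Dehn twists} along $Y$.

\begin{bigthm}\label{thm:smooth}
The map $\pi_0\Lin(X)\ra\pi_0\BlockDiff(X)$ has finite kernel and its image has finite index. If $G$ has odd order, it is an isomorphism.
\end{bigthm}

So $\pi_0\BlockDiff(X)$ is virtually free abelian, of the same rank $r(Y)$ as $\pi_1\Isom(Y)$. This rank is $2$ for the lens spaces $L(p,q)$ with $q\not\equiv\pm1\bmod p$. It is $0$ if $G$ has order two, or is nonabelian and conjugate in $\oO(4)$ to a subgroup of $\SU(2)$, and it is $1$ in all other cases. Since $X$ has only finitely many homotopy classes of self-equivalences, homotopy does not imply pseudoisotopy on $X$ as soon as $r(Y)>0$.

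\begin{nex}For $p$ odd and $q^2\not\equiv\pm1\bmod p$ we get
\[\pi_0\BlockDiff(S^1\times L(p,q))\cong(\bfZ^2\rtimes_{-1}\bfZ/2)\times\bfZ/2,\]
and the classes that are homotopic to the identity form a copy of $\bfZ^2$.
\end{nex}

Surgery theory predicts much more. Let $n(G)$ be the number of conjugate pairs of nonreal irreducible characters of $G$, so $n(\bfZ/p)=\lfloor(p-1)/2\rfloor$. Let $\cS$ be the smooth simple structure group of $X\times I$ relative to the boundary, and let $\cS^\triv\subseteq\cS$ be the subgroup, considered in \cite{KK}, of those elements whose underlying $s$-cobordism is a product.

\begin{bigthm}\label{thm:top}
The groups $\pi_0\BlockHomeo(X)$ and $\cS$ are virtually free abelian of rank $n(G)$. If $n(G)>r(Y)$, for instance if $Y$ is a lens space of order at least $7$, then the image of $\pi_0\BlockDiff(X)$ has infinite index in $\pi_0\BlockHomeo(X)$, and $\cS^\triv$ has infinite index in $\cS$.
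\end{bigthm}

For the binary tetrahedral group, the smooth group is finite and the topological one has rank two. Every element of $\cS$ becomes a product after stabilisation \cite{Quinn}, so Theorem~\ref{thm:top} shows that the stabilisation in the method of \cite{KK} cannot in general be avoided.

Both theorems rest on a result from gauge theory. Let $\cD$ be the group of orientation-preserving diffeomorphisms of the universal cover $\bfR\times S^3$ that commute with the deck group $\bfZ\times G$. Let $K$ be the identity component of the centraliser of $G$ in $\SO(4)$. A loop $\theta\colon\bfR/\bfZ\ra K$ gives a Dehn twist $\tau_\theta(x,y)=(x,\theta(x)y)$ in $\cD$. An element $\varphi\in\cD$ induces a diffeomorphism of $X$ whose mapping torus $N_\varphi$ comes with a $G$-cover, so each unitary representation $V$ of $G$ has an Atiyah--Patodi--Singer invariant $\rho_V(\varphi)\coloneqq\rho_V(N_\varphi)$.

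\begin{bigthm}\label{thm:gauge}
There is a homomorphism $m\colon\cD\ra\pi_1(K)$ with $m(\tau_\theta)=[\theta]$ such that every $\varphi\in\ker(m)$ is $(\bfZ\times G)$-equivariantly homotopic to the identity and has $\rho_V(\varphi)=0$ for all $V$.
\end{bigthm}

\begin{nrem}Theorem~\ref{thm:smooth} is a $4$-dimensional analogue of Gluck's theorem on $S^1\times S^2$ \cite{Gluck}. For isotopy in place of pseudoisotopy the analogue fails already for $S^1\times S^3$ \cite{BG}. The first sentence of Theorem~\ref{thm:top} is standard surgery theory; compare \cite{HJ,KS}. Nontrivial smooth $5$-dimensional $s$-cobordisms go back to Donaldson \cite{Donh}, and Galvin \cite{Galvin} found nonsmoothable homeomorphisms that are homotopic to the identity. His obstruction is stable and $2$-torsion, whereas the one here is unstable and torsion free.

The proof of Theorem~\ref{thm:gauge} borrows several ideas: invariant charge one instantons on $S^4$ \cite{Furuta,HL}, instantons as a constraint on $\rho$-invariants of $3$-manifolds \cite{FS}, gauge theory on periodic ends \cite{Taubes}, one-parameter families as a tool for diffeomorphisms \cite{Ruberman}, and the use of a larger moduli space to get relations on its reducible locus \cite{PT}.
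\end{nrem}

\subsection*{Proof of Theorem~\ref{thm:smooth}}
We assume Theorem~\ref{thm:gauge}. As in \cite{KK} and \cite[Chapter 10]{Wall}, there are exact sequences
\begin{equation}\label{equ:surgery}
\begin{gathered}
\pi_0\hAut_\partial(X\times I)\lra\cS^\triv\lra\pi_0\BlockDiff(X)\lra\pi_0\hAut(X),\\
L_6^s(\bfZ[\bfZ\times G])\lra\cS\lra[\Sigma X_+,\GO]_*\lra L_5^s(\bfZ[\bfZ\times G]).
\end{gathered}
\end{equation}
We study them by means of two constructions:
\begin{enumerate}[leftmargin=0.8cm,label=(\Roman*)]
\item For a closed oriented $5$-manifold $N$ with a $G$-cover, $\rho_V(N)$ is the $\eta$-invariant of the odd signature operator twisted by $V$; the untwisted one vanishes in this dimension. If $N$ bounds over $BG$, then $\rho_V(N)$ is, up to sign, the $V$-twisted signature of a nullbordism \cite[II]{APS}. Gluing the two ends of an $s$-cobordism defines $\rho_V$ on $\cS$. We write $\rho$ for the collection of all $\rho_V$.
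\item\label{enum:K3} For a loop $\gamma$ in $X\times I$, replacing $\gamma\times D^4$ by $\gamma\times(K3\setminus \mathrm{int}\,D^4)$ gives a normal map with invariant $\nu_\gamma\in[\Sigma X_+,\GO]_*$. The only nonzero homotopy groups of $\GO$ up to degree $5$ are $\pi_2=\bfZ/2$ and $\pi_4=\bfZ$, the latter generated by $K3\ra S^4$. So the $\nu_\gamma$ with $\gamma\in\oH_1(X)$ make up the kernel of $[\Sigma X_+,\GO]_*\ra\oH^1(X;\bfZ/2)$. If $\gamma$ has infinite order, then $\nu_\gamma$ has a nonzero codimension one signature, hence a nonzero surgery obstruction.
\end{enumerate}

\noindent The facts we need are these.
\begin{enumerate}[leftmargin=0.8cm,label=(\alph*),series=facts]
\item\label{enum:rho-hom} \emph{$\rho$ is additive on $\cD$, and vanishes on elements that are pseudoisotopic to the identity on $X$.} For $V$ irreducible and nontrivial, an $X$-bundle over a pair of pants has no $V$-twisted homology, which gives additivity. A pseudoisotopy to the identity lifts to one from $\varphi$ to a central deck transformation. Some power of that induces the identity on $S^1\times S^3$, so it has $\rho=0$.

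\item\label{enum:rho-twist} \emph{The homomorphism $\theta\mapsto\rho(\tau_\theta)$ on $\pi_1(K)$ has finite kernel.} We may take $\theta$ to be a homomorphism. The $G$-cover of $N_{\tau_\theta}$ bounds a linear $D^4$-bundle over $T^2$, which has no third homology. Suppose that $g\neq1$ rotates two orthogonal planes by $\alpha$ and $\beta$, and that $\theta$ rotates them with weights $a$ and $b$. By the $G$-signature theorem \cite[6.12]{AS}, the $\rho_V$ are the Fourier coefficients of the class function
\[g\longmapsto\pm i\big(a\csc^2\tfrac\alpha2\cot\tfrac\beta2+b\cot\tfrac\alpha2\csc^2\tfrac\beta2\big).\]
So they all vanish only if $a\sin\beta+b\sin\alpha=0$ for all $g$. For $L(p,q)$ with $q\not\equiv\pm1$ we have $K=T^2$, and independence of characters gives $a=b=0$. In the other cases with $\pi_1(K)$ infinite, we can conjugate $G$ into $\oU(2)$ so that it does not lie in $\SU(2)$ and the Hopf circle $a=b=1$ spans $\pi_1(K)\otimes\bfQ$ (see \cite[\S4]{Scott}). The condition then says that all $g\in G$ have real trace. As $G$ acts freely, this would force $G\subset\SU(2)$.

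\item\label{enum:rho-finite} \emph{Only finitely many elements of $\cS$ have $\rho=0$.} By \ref{enum:K3}, the image of $L_6^s(\bfZ[\bfZ\times G])$ has finite index in $\cS$. This $L$-group is $L_6^s(\bfZ[G])\oplus L_5^h(\bfZ[G])$ by \cite{ShanesonProduct}, and its action changes $\rho$ by the multisignature. The second summand is finite. The first is finitely generated of rank $n(G)$, and the multisignature has finite kernel on it (see \cite[13A]{Wall}, \cite{HT}).
\end{enumerate}

\noindent If $G$ has odd order $p$ then it is cyclic, and we can say more.
\begin{enumerate}[resume*=facts]
\item\label{enum:rho-odd} \emph{Every $w\in\cS$ with $\rho(w)=0$ comes from $\pi_0\hAut_\partial(X\times I)$.} Let $h$ be the self-equivalence of $X\times I$ that pinches off a $5$-sphere and maps it in by the generator of $\pi_5(X)=\pi_5(S^3)$. Its lift to $S^1\times S^3\times I$ is the $p$th power of the self-equivalence of \cite[pp.\,349--350]{ShanesonLow}, whose normal invariant is nonzero in $\oH^1(S^1\times S^3;\bfZ/2)$. As $p$ is odd, $h$ maps to the generator of $\oH^1(X;\bfZ/2)=\bfZ/2$. Stacking with $h$ does not change $\rho$, so by \ref{enum:K3} we may assume that $w$ has normal invariant $\nu_\gamma$ with $\gamma\in G$.

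The closed manifold obtained from $w$ is then bordant over $BG$ to $(X\times S^1)\sqcup(\gamma\times K3)$. If $\gamma\ne1$, choose a character $\chi$ with $\chi(\gamma)=e^{2\pi ia/p}$ and $0<a<p$. Then $\rho_\chi(w)\equiv\pm16(1-2a/p)\not\equiv0\bmod\bfZ$. Hence $\gamma=1$ and $w$ comes from the $L$-group. For $p$ odd, $L_5^h(\bfZ[G])$ vanishes and the kernel of the multisignature on $L_6^s(\bfZ[G])$ is $L_6(\bfZ)$ \cite[\S10]{HT}. The latter acts trivially since there are no exotic $5$-spheres, so $w$ is trivial.

\item\label{enum:pi1} \emph{Every diffeomorphism of $X$ acts on $\pi_1(X)$ as a linear one does.} It induces an automorphism of $G$, and its lift to $\bfR\times S^3$ yields an equivariant $h$-cobordism between the given action on $S^3$ and the action twisted by this automorphism. Free linear actions of a cyclic group that are equivariantly $h$-cobordant are linearly isomorphic \cite[\S7]{AB}, so an isometry of $Y$ induces the automorphism. The automorphisms of $\bfZ\times G$ that fix $G$ are induced by the reflection of $S^1$ and by the loops in $\Isom(Y)$ that come from paths in $K$ from $1$ to an element of $G\subset K$.
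\end{enumerate}

\noindent We now put these together. The group $\bfZ\times G$ has finitely many automorphisms, so the image of $\cD$ in $\pi_0\BlockDiff(X)$ has finite index. By Theorem~\ref{thm:gauge}, each element of $\cD$ is the product of some $\tau_\theta$ and some $\varphi\in\ker(m)$, and a homotopy from $\varphi$ to the identity lifts the class of $\varphi$ to an element of $\cS^\triv$ with $\rho=0$. By \ref{enum:rho-finite} the $\tau_\theta$ therefore form a subgroup of finite index in $\pi_0\BlockDiff(X)$. They also have finite index in $\pi_0\Lin(X)$, so the kernel is finite by \ref{enum:rho-hom} and \ref{enum:rho-twist}.

Let $G$ have odd order $p$. A diffeomorphism that is the identity on $\pi_1(X)$ has degree $1$ modulo $p$, so it comes from $\cD$. Surjectivity thus follows from \ref{enum:pi1} and \ref{enum:rho-odd}. The centraliser of $G$ in $\oO(4)$ is $T^2$ or $\oU(2)$, so it equals $K$, and a linear diffeomorphism that is the identity on $\pi_1(X)$ is isotopic in $\Lin(X)$ to some $\tau_\theta$. Since $\pi_1(K)$ is torsion free, injectivity follows from \ref{enum:rho-hom} and \ref{enum:rho-twist}.

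\subsection*{Proof of Theorem~\ref{thm:top}}
The space $\Map_G(S^3,S^3)$ consists of the sections of an $S^3$-bundle over the rational homology sphere $Y$. Its components are distinguished by the degree and have finite $\pi_1$ and $\pi_2$. Its free loop space is equivalent to the space of equivariant self-maps of $\bfR\times S^3$. It follows that $\pi_0\hAut(X)$ is finite, and that the rotation of $S^1$ generates a subgroup of finite index in $\pi_1\hAut(X)=\pi_0\hAut_\partial(X\times I)$. The rotation is trivial in $\cS$, so $\cS^\triv\ra\pi_0\BlockDiff(X)$ has finite kernel and image of finite index. The same holds in the topological category, where moreover all $s$-cobordisms are products because $\bfZ\times G$ is good \cite[7.1A]{FQ}.

In both categories the image of $L_6^s(\bfZ[\bfZ\times G])$ in the structure group has finite index, as in \ref{enum:rho-finite}. The kernel is finite too, since $\oH_2(X;\bfQ)=0$ implies that $X\times D^2$ has only finitely many normal invariants relative to its boundary. This $L$-group has rank $n(G)$, which proves the first claim. The second follows because $\pi_0\BlockDiff(X)$, and with it $\cS^\triv$, has rank $r(Y)$ by Theorem~\ref{thm:smooth}.

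\subsection*{Proof of Theorem~\ref{thm:gauge}}
We attach to $\varphi$ a closed surface of $\SU(2)$-instantons and define $m(\varphi)$ as a characteristic number of this surface. Adding a flat bundle $V$ turns the surface into the reducible locus of a compact moduli space of higher rank. This forces a Chern number to vanish, and the Chern number turns out to be a combination of $\rho$-invariants. The set-up is as follows; see \cite[\S\S3--7]{Taubes} and \cite[Chapters 3--4]{DonFloer} for the analytic foundations.

\begin{enumerate}[leftmargin=0.8cm,label=(\Roman*),start=3]
\item Let $\hat X=\bfR\times Y$, with coordinate $x$ on $\bfR$ and unit translation $T$. We regard representations of $G$ as flat bundles. Since $Y$ is spin, $G$ lifts to $\Spin(4)$. The standard anti-self-dual connection of charge one on $\bfR\times S^3=S^4\setminus\{\text{poles}\}$ is $\Spin(4)$-invariant, and its fibres over the poles $x=-\infty$ and $x=+\infty$ are the two half-spin representations $Q$ and $R$. The isometries $Q\ra R$ of determinant one form a copy of the $\Spin(4)$-space $S^3$. As $G$ acts freely on it, we have
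\begin{equation}\label{equ:free}
\tr Q(g)\neq\tr R(g)\ \text{ for all } g\neq1,\qquad\text{and}\qquad\Hom_G(Q,R)=0.
\end{equation}
At least one of $Q$ and $R$ is reducible over $G$, since $G$ is conjugate into $\oU(2)$.

\item Fix an $\SU(2)$-bundle $E\ra\hat X$ with a connection $A^0$ of charge $1/|G|$ that equals the flat connections $Q$ and $R$ on the two ends. Let $V$ be zero or an irreducible representation. Let $\cC_V$ be the space of connections $(A^0\oplus V)+a$, with $a$ trace free and of class $L^2_{3,\delta}$, modulo determinant one gauge transformations in $1+L^2_{4,\delta}$. The weight is $e^{\delta|x|}$, where $\delta>0$ is small enough for \ref{enum:fredholm} and \ref{enum:compact} below. This space of \emph{framed} connections is a connected Hilbert manifold. The compact group $\Gamma_V$ of pairs of determinant one automorphisms of the unitary representations $Q\oplus V$ and $R\oplus V$ acts on it by changing the framings.

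We drop $V$ from the notation if it is zero. Then $\Gamma/{\pm1}=K$. A reducible connection on $E$ would have charge zero, so $\cC\ra\cB\coloneqq\cC/K$ is a principal $K$-bundle. The groups $\pi_j(\cC)=[\Sigma^jY_+,S^3]_*$ are finite for $j=1,2$.

\item Bundles with given determinant and given ends are classified by their charge, so $\cD$ acts on $\cC_V$ by pullback, commuting with $\Gamma_V$. For $\varphi\in\cD$ choose $T$-invariant metrics $g_t$ on $\hat X$, for $t\in\bfR$, such that $g_0$ is the product metric and $g_{t+1}=\varphi^*g_t$. Let $\bfZ^2$ act on $\bfR\times\cC_V$ by $(t,A)\mapsto(t,T^*A)$ and $(t,A)\mapsto(t+1,\varphi^*A)$. The action is free and proper, as $T$ translates the centre of mass of $|F_A|^2$. Write $\cC_V^\varphi$ for the quotient, $\cB^\varphi=\cC^\varphi/K$, and $\cM_V\subset\cC_V^\varphi$ for the zero set of the $\Gamma_V$-equivariant section $(t,A)\mapsto F_A^{+,g_t}$.

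\item For a bundle with a connection $A$ that has flat limits there is the complex
\[\Omega^0\xrightarrow{\ d_A\ }\Omega^1\xrightarrow{\ d_A^+\ }\Omega^+\]
of weighted Sobolev spaces, which we call \emph{framed}. The \emph{unframed} complex also allows sections in $\Omega^0$ that are asymptotic to parallel ones. With coefficients in $\mathfrak{su}(E\oplus V)$, they are the deformation complexes for fixed $t$ of $\cM_V$ and of $\cM_V/\Gamma_V$. At a connection $A\oplus V$ the coefficients split as $\mathfrak{su}(E)\oplus\mathfrak u(V)\oplus\Hom(V,E)$. Let $I_V=[\oH^1]-[\oH^0]-[\oH^2]$ be the complex index bundle over $\cC^\varphi$ of the unframed complex with coefficients $\Hom(V,E)$.
\end{enumerate}

\noindent We first record the basic properties of the moduli spaces.
\begin{enumerate}[resume*=facts]
\item\label{enum:fredholm} \emph{The complexes are Fredholm.} Consider $\Omega^0\ra\Omega^1\ra\Omega^+$ on the closed manifold $(X,g_t)$, twisted by an irreducible representation $U$ of $G$ and by the flat line bundle with holonomy $z\in\mathbf C^\times$ along $S^1$. For $|z|=1$ the second twisted cohomology of $X$ vanishes, so $d^+$ is onto. By compactness it stays onto for $|\log|z||\le\delta$ and all $t$, if $\delta$ is small. The Euler characteristic is zero, and $\oH^0=0$ unless $U$ is trivial and $z=1$. With this one exception, the complex is therefore exact for $|\log|z||\le\delta$. Exactness for $|z|=e^{\pm\delta}$ is the Fredholm criterion of \cite[\S4]{Taubes}.

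\item\label{enum:round} \emph{For $g_0$, the instantons in $\cB$ are the translates $A_s$, $s\in\bfR$, of the standard one, and they are regular. The bundle $I_V$ has rank zero.} An instanton extends to a $G$-invariant one of charge one on $S^4$, and its unframed complexes compute the invariant part of the corresponding cohomology on $S^4$. The charge one moduli space of $S^4$ is hyperbolic $5$-space and is regular \cite{AHS}, and $G$ fixes only the geodesic between the poles. Two lifts of the $G$-action to such an instanton differ by some $e\colon G\ra\{\pm1\}$. If both have limits $Q$ and $R$, then $\tr Q$ and $\tr R$ vanish wherever $e=-1$, so $e$ is trivial by \eqref{equ:free}. With coefficients in $E$, the complex on $S^4$ has $\oH^0=0$, it has $\oH^2=0$ by the Weitzenb\"ock formula, and its index is $2c_2(E)-\operatorname{rank}(E)=0$. So it is acyclic, as are its isotypic components.

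For any $g_t$, the unframed complex with flat coefficients $\mathfrak u(V)$ has $\oH^0=\bfR$ and $\oH^1=\oH^2=0$. Indeed $d^+a=0$ implies $da=0$ by Stokes' theorem, so $\oH^1=0$, and the index can be computed on $S^4$. Counting the parameter $t$, the virtual dimension of $\cM/K$ is thus $2$, and that of $\cM_V/\Gamma_V$ is $1$ if $V\ne0$.

\item\label{enum:compact} \emph{$\cM_V$ is compact.} Let $t\in[0,1]$, lift a finite energy instanton to $\bfR\times S^3$, and let $J(x)$ be its charge on $[x,\infty)\times S^3$. Modulo $\bfZ$ and up to sign, $J(x)$ is the Chern--Simons invariant of the slice at $x$. In particular the total charge is an integer. A connection on $S^3$ with small curvature has Chern--Simons invariant bounded by a multiple of $\|F\|^2_{L^2}$. The metrics $g_t$ are uniformly equivalent to $g_0$, so Uhlenbeck's estimates give $J\le-CJ'$ once $J$ is small. The curvature and its derivatives then decay exponentially, with uniform constants (cf.\ \cite[\S4.2]{DonFloer}). We take $\delta$ smaller than the rate of decay.

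Given a sequence in $\cM_V$, use the $\bfZ^2$-action to arrange that $t\in[0,1]$ and that $J=\tfrac12$ somewhere in $[0,1]$. The charge on $\hat X$ is $1/|G|<1$, so no bubble can form, and a subsequence converges on compact sets up to gauge. The limit has a slice with Chern--Simons invariant $\tfrac12$, so it is not flat, and its charge upstairs must be $1$. Hence no energy is lost at the ends and the decay is uniform along the subsequence. As $\Gamma_V$ is compact, a further subsequence converges in $\cC_V^\varphi$.

\item\label{enum:reducible} \emph{For $V\neq0$, the points of $\cM_V$ with infinite stabiliser form the orbits of the $A\oplus V$ with $A\in\cM$, and these orbits are parametrised by $\cM/K$.} Split an instanton into irreducible summands. Their charges upstairs are nonnegative integers with sum $1$, so all but one of them are flat. The flat part is a subrepresentation of both $Q\oplus V$ and $R\oplus V$, hence is $0$ or $V$ by \eqref{equ:free}. In the first case the stabiliser is finite. In the second, the other summand is an $\SU(2)$-instanton from $Q$ to $R$, and the stabiliser is the one-dimensional group of scalars $(\lambda,\mu)$ on $E$ and $V$ with $\lambda^2\mu^{\dim V}=1$.

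\item\label{enum:orient} \emph{The moduli spaces are oriented, invariantly under $\Gamma_V$.} The determinant line is orientable over $\bfR\times\cC_V$, because compactly supported gauge transformations preserve orientations by excision and \cite{DonOrient} (cf.\ \cite[\S5.4]{DonFloer}). Since $Q$ or $R$ is reducible, $\Gamma_V$ is generated by its identity component and the scalar $(-1,1)$. The latter fixes $A\oplus V$ and acts nontrivially only on the complex summand $\Hom(V,E)$, so $\Gamma_V$ preserves orientations.

It remains to check that $\bfZ^2$ does, and by the splitting at $A\oplus V$ we may assume $V=0$. Orient the line $\{A_s\}$ by $s$. This orientation is preserved by $T$, and the line descends to a loop $\ell$ in $\cB/T$ that winds once in the direction of $T$. After a small perturbation, the instantons for $t\in[0,1]$ form a compact oriented cobordism $\Sigma_\varphi$ in $\cB/T$ from $\ell$ to $\varphi^*\ell$. So the orientation that $\varphi^*\ell$ gets from the determinant line has the same winding number as $\ell$. This is also true of the orientation transported by $\varphi$, so the two agree.
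\end{enumerate}

\noindent Closing up $\Sigma_\varphi$ gives a class $[\Sigma]\in\oH_2(\cB^\varphi;\bfZ)$. It has degree $\pm1$ over $B\bfZ^2=T^2$, since its slice at $t=0$ is $\ell$. We define $m(\varphi)\in\oH_2(BK)=\pi_1(K)$ to be the characteristic number of the $K$-bundle $\cC^\varphi\ra\cB^\varphi$ on $[\Sigma]$.

\begin{enumerate}[resume*=facts]
\item\label{enum:m} \emph{$m$ is a homomorphism and $m(\tau_\theta)=[\theta]$.} The standard framings of the $A_s$ lift $\ell$ to a loop $\tilde\ell$ in $\cC/T$, and $m(\varphi)$ is the total obstruction to extending $\tilde\ell$ and $\varphi^*\tilde\ell$ to a lift of $\Sigma_\varphi$. Decreasing $\delta$ changes neither the moduli space nor the cohomology of its deformation complexes. The space of metrics is convex and \ref{enum:compact} holds in compact families, so $m(\varphi)$ does not depend on the path $g_t$. Concatenating paths shows that $m$ is additive.

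Every class in $\pi_1(K)$ has a representative $\theta(x)=\exp(x\xi)$. Put $\Phi_t(x,y)=(x,\exp(tx\xi)y)$ and $g_t=\Phi_t^*g_0$. The instantons are the $\Phi_t^*A_s$, and they are regular by \ref{enum:round}, so $\cM/K$ is a torus. We have $\Phi_t\tau_\theta=\Phi_{t+1}$ and $\Phi_tT=\exp(t\xi)T\Phi_t$. By $\Spin(4)$-invariance, rotating $A_s$ by an element of $K$ amounts to changing its framing by that element. So the $K$-bundle over the torus has clutching function $t\mapsto\exp(t\xi)$, up to a universal sign that we absorb into $m$.

\item\label{enum:homotopy} \emph{If $m(\varphi)=0$, then $[\Sigma]$ lifts to $\cC^\varphi$ and $\varphi$ is equivariantly homotopic to the identity.} After joining its components by tubes, $\Sigma_\varphi$ lifts to a homology from $\tilde\ell$ to $\varphi^*\tilde\ell$, which gives the first claim. Parallel transport along $\bfR\times\{y\}$ is an isometry $Q\ra R$, so we get a map $\hol\colon\cC/T\ra\Map_G(S^3,S^3)$. We identify the target with $S^3$ in such a way that $\hol(A_s)$ is the identity.

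Write $\varphi=(\varphi_1,\varphi_2)$. Then $\hol(\varphi^*A_s)(y)$ is the parallel transport of $A_s$ along $x\mapsto\varphi(x,y)$. Deform this curve linearly in its first coordinate to $x\mapsto(x,\varphi_2(x,y))$, and then through the curves $x\mapsto(x,\varphi_2(s+\lambda(x-s),y))$ with $\lambda$ going from $1$ to $0$. This gives a homotopy from $\hol(\varphi^*\tilde\ell)$ to the loop $s\mapsto\varphi_2(s,-)$. That loop thus lies in the component of the identity and is nullhomologous. The space $\Map_G(S^3,S^3)$ is a torsor over the gauge group of $Q$ on $Y$, so it has abelian fundamental groups. Hence the loop is nullhomotopic, which is the second claim.
\end{enumerate}

\noindent From now on we assume $m(\varphi)=0$ and regard $[\Sigma]$ as a class in $\cC^\varphi$. The key point is the following.

\begin{enumerate}[resume*=facts]
\item\label{enum:localise} \emph{$\langle c_1(I_V),[\Sigma]\rangle=0$ for every irreducible $V$.} By \ref{enum:compact} we can choose a finite-dimensional unitary representation $U$ of $\Gamma_V$ and an equivariant bundle map $\psi$ from $U$ to the bundle of self-dual forms that spans the cokernel of the linearised equation at each point of $\cM_V$. Near $\cM_V\times\{0\}$, the solutions $(t,A,v)$ of $F_A^+=\psi(v)$ form a finite-dimensional $\Gamma_V$-manifold $M$. The map $v\colon M\ra U$ is equivariant and has zero set $\cM_V$.

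By \eqref{equ:free}, $V$ has multiplicity one in $Q\oplus V$ or in $R\oplus V$. Let $\chi\colon\Gamma_V\ra\oU(1)$ be the action on this copy of $V$. By \ref{enum:reducible}, and after shrinking $M$, the group $\ker(\chi)$ acts with finite stabilisers. So $O=M/\ker(\chi)$ is an orbifold with a circle action, oriented by \ref{enum:orient}. By \ref{enum:round}, $U$ descends to an equivariant bundle of real rank $\dim O-2$. Pulling back an equivariant Thom form along $v$ gives a compactly supported, equivariantly closed form of degree $\dim O-2$, whose integral vanishes for degree reasons.

We compute this integral by the localisation formula \cite[Theorem 2.1]{Meinrenken}. The fixed part of $(O,U,v)$ is a finite-dimensional model for the instanton equation on connections that preserve the splitting $E\oplus V$. By \ref{enum:round}, the $\mathfrak u(V)$-component of this equation cuts out the flat connection transversally. With \ref{enum:reducible}, it follows that the fixed part of $v$ cuts out a nonzero rational multiple of $[\Sigma]$. Along the zero set, the normal bundle of the fixed locus minus the moving part of $U$ is $I_V$. This bundle has rank zero and the circle acts on it with a single weight $k\ne0$, so its equivariant Euler class is $1+c_1(I_V)/(k\zeta)+\cdots$, where $\zeta$ generates $\oH^2(B\oU(1))$. The integral is therefore a nonzero multiple of $\zeta^{-1}\langle c_1(I_V),[\Sigma]\rangle$.
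\end{enumerate}

\noindent It remains to express this Chern number through $\rho$-invariants. The mapping torus $N=N_\varphi$ is a quotient of $\hat X\times\bfR$ by $\bfZ^2$ and fibres over the $t$-circle with fibres $(X,g_t)$. To a real elliptic operator $D$ between bundles of forms along the fibres we associate the self-adjoint operator
\begin{equation}\label{equ:B}
B(D)=i\omega(\epsilon\nabla_t+\bbD),\qquad\text{where }\ \bbD=\begin{pmatrix}0&D^*\\D&0\end{pmatrix}\ \text{ and }\ \omega=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\end{equation}
on $N$. Here $\epsilon>0$ is small, and $\nabla_t=\partial_t+\alpha$, with $\alpha$ the symmetric degree-preserving endomorphism that makes $\nabla_t$ unitary for the fibrewise $L^2$-metrics. Put $D^\pm=(d^*,\sqrt2\,d^\pm)\colon\Omega^1\ra\Omega^0\oplus\Omega^\pm$.

\begin{enumerate}[resume*=facts]
\item\label{enum:eta} \emph{If $D$, twisted by a representation $U$, is invertible on all fibres, then so is $B(D)\otimes U$, and its $\eta$-invariant is a deformation invariant.} Invertibility for small $\epsilon$ follows from $B(D)^2=\bbD^2-\epsilon^2\nabla_t^2-\epsilon[\nabla_t,\bbD]$, as the commutator is a first order operator along the fibres. Any self-adjoint elliptic operator $B$ that is $i$ times a real operator satisfies $\eta(B\otimes\overline U)=-\eta(B\otimes U)$. Along a path of such operators with $B\otimes U$ invertible, the derivative of $\eta$ is the integral of a local density \cite[III]{APS}. It is thus the same for $U$ and $\overline U$, so it vanishes.

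For $U$ irreducible and nontrivial we set $\eta^\pm(U)=\eta(B(D^\pm)\otimes U)$. We set $\eta^\pm=0$ on the trivial representation and extend additively to the representation ring.

\item\label{enum:signature} \emph{$\rho_U(\varphi)=\pm2\eta^+(U)$.} We may assume that $U$ is irreducible and nontrivial. The operator $d+d^*\colon\Omega^{\mathrm{odd}}\ra\Omega^{\mathrm{even}}$ along the fibres is $D^+\oplus D^-$. Passing from the parity grading to the Hodge grading reverses $\omega$ on one of the two summands, which changes the sign of its $\eta$-invariant. For the metric $g_t+\epsilon^{-2}dt^2$, the odd signature operator of $N$ is, up to sign, the operator \eqref{equ:B} for the Hodge grading, plus $i$ times a real zeroth order term of size $O(\epsilon)$ from the second fundamental form. So $\rho_U(\varphi)=\pm(\eta^+(U)-\eta^-(U))$ by \ref{enum:eta}.

By the adiabatic limit formula for invertible families \cite[Theorem 4.35]{BC}, the sum $\eta^+(U)+\eta^-(U)$ is a constant multiple of
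\[\int_{S^1}\int_0^\infty\operatorname{str}\big([\nabla_t,\bbD]\,\bbD\,e^{-u\bbD^2}\big)\,du\,dt,\]
with $\bbD=d+d^*$ and the parity grading. The integrand vanishes by a computation as in \cite{BL}. Namely $[\nabla_t,d]=[\alpha,d]$, so $[\nabla_t,\bbD]=[\alpha,d-d^*]$. The odd operator $d-d^*$ anticommutes with $\bbD$, so the argument of the supertrace is, up to sign, the supercommutator of $d-d^*$ with $\alpha\bbD e^{-u\bbD^2}$.

\item\label{enum:index} \emph{There is a constant $\kappa$ such that for all irreducible $V$}
\[\pm2\langle c_1(I_V),[\Sigma]\rangle=\eta^+\big((Q-R)\otimes V^*\big)+\kappa\dim V.\]
As $\pi_1(\cC)$ and $\pi_2(\cC)$ are finite, $\oH_2(\cC^\varphi;\bfQ)\ra\oH_2(T^2;\bfQ)$ is an isomorphism. We may thus replace $\Sigma$ by any torus of degree $\pm1$. By \ref{enum:homotopy} there are maps $H_t=(h_t,q_t)\colon\hat X\ra\bfR\times Y$, covered by $(\bfZ\times G)$-equivariant ones, with $H_0=\mathrm{id}$ and $H_{t+1}=H_t\varphi$. The connections $(h_t-s,q_t)^*A^0$ for $(s,t)\in\bfR^2$ define such a torus. The total space $(\hat X\times\bfR^2)/\bfZ^2$ of this family is $N\times\bfR$, with coordinate $u=h-s$ on the second factor, and the connections are pulled back along $(u,q)$. We take $A^0$ in temporal gauge.

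The index bundles of the framed and unframed complexes differ by a trivial bundle, so we use the framed one. Its weight is equivalent to $e^{\delta w(u)}$, with $w$ smooth and $w(u)=|u|$ for large $|u|$. Conjugating by the weight, we get a Fredholm family $D_{s,t}$ on unweighted spaces: it is $D^+$ with coefficients $\Hom(V,E)$, but with $d_A$ replaced by $d_A-\delta w'(u)\,dh\wedge$. On $N\times\bfR$, consider
\[P=\epsilon\nabla_s+i\omega(\epsilon\nabla_t+\bbD_{s,t}).\]
We compute the index of $P$ in two ways.

First, add a map from a trivial bundle of finite rank over $T^2$ to make every $D_{s,t}$ surjective. This changes $P$ by a summand of index zero and by a compact operator. The kernels now form a vector bundle. Dropping the part of $\nabla$ that mixes it with its orthogonal complement is another compact change, after which $P$ splits. One summand is the $\bar\partial$-operator of $T^2$ twisted by the kernel bundle. On the other, $\bbD_{s,t}$ is invertible and the cross terms in $P^*P$ and $PP^*$ are $\epsilon$ times commutators $[\nabla,\bbD_{s,t}]$, so this summand is invertible for small $\epsilon$, as in \ref{enum:eta}. By the Riemann--Roch theorem, the index of $P$ is $\pm\langle c_1(I_V),[\Sigma]\rangle$.

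Second, in the coordinates of $N\times\bfR$, the operator $P$ is the case $\lambda=1$ of
\[P_\lambda=(-\epsilon+\lambda\sigma)\partial_u+B_u,\qquad\lambda\in[0,1].\]
Here $B_u$ is the self-adjoint operator on $N$ obtained by freezing $u$, and $\sigma=[B_u,h]$ is a skew-adjoint bundle map. Each $P_\lambda$ is elliptic. For $\pm u$ large, $B_u$ is constant. It is the operator \eqref{equ:B} for $D^+$ with $d$ replaced by $d\mp\delta\,dh\wedge$, twisted by $R\otimes V^*$ or $Q\otimes V^*$ respectively, and it is invertible by \ref{enum:fredholm} and \ref{enum:eta}. On the ends, the Fourier transform of $P_\lambda$ is $-i\epsilon\mu+(B_{\pm\infty}+i\lambda\mu\sigma)$. This is invertible for $\mu=0$, and also for real $\mu\ne0$ because the bracket is self-adjoint. So all $P_\lambda$ are Fredholm \cite{LM}, and $P$ has the same index as $P_0$. By \cite[III, \S7]{APS}, this is up to sign $\tfrac12(\eta(B_{-\infty})-\eta(B_{+\infty}))$ plus the integral of a local density. As $V$ is flat, the integral is proportional to $\dim V$.

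Finally, decompose $Q\otimes V^*$ and $R\otimes V^*$ into irreducibles $U$. A trivial $U$ contributes zero to $\eta(B_{\pm\infty})$ since it is real. For any other $U$ we may let $\delta$ tend to zero through invertible operators by \ref{enum:fredholm}, so it contributes $\eta^+(U)$ by \ref{enum:eta}.
\end{enumerate}

\noindent We can now finish the proof. By \ref{enum:m} and \ref{enum:homotopy}, only the vanishing of $\rho(\varphi)$ for $\varphi\in\ker(m)$ is left. By \ref{enum:localise} and \ref{enum:index}, we have $\eta^+((Q-R)\otimes V^*)=-\kappa\dim V$ for all irreducible $V$, hence for all virtual representations $V$. The product of $Q-R$ with the regular representation is zero, so $\kappa=0$. By \eqref{equ:free}, the character of $Q-R$ vanishes only at the identity, so $Q-R$ generates the augmentation ideal of the rational representation ring. Thus $\eta^+$ vanishes on this ideal. It also vanishes on the trivial representation, so $\eta^+=0$, and $\rho(\varphi)=0$ by \ref{enum:signature}.

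\begin{nrem}For $G$ of even order we have not determined the finite index in Theorem~\ref{thm:smooth}. The proof also concerns only the standard smooth structure on $X$, which enters through the product metric in \ref{enum:round}.
\end{nrem}

\end{document}
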